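\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbf V}
\newcommand{\bff}{\mathbf f}
\newcommand{\nm}{\nabla_{\!\mu}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Water waves with a shoreline and the physical vacuum]
{Water waves with a shoreline: uniform well-posedness and the physical vacuum limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For adiabatic exponent two, the compressible Euler equations in a physical vacuum
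are also the shallow water equations with a moving shoreline. In this role they are
meant to approximate gravity water waves in a domain with an edge. The classical
justifications of the approximation, however, require the depth to be bounded from below.

We remove this restriction, in all dimensions and over any smooth bottom. We prove
that the water wave equations with a moving shoreline are well-posed on a time
interval independent of the small shallowness parameter. Their solutions converge to
the physical vacuum flow at the formally predicted rate, with any prescribed number of
derivatives up to the shoreline, for as long as that flow is smooth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider an ideal incompressible fluid under gravity, which covers part of a
solid bottom $z=b(x)$, $x\in\R^d$. The physical case is $d=2$. The fluid has
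\emph{depth} $h(t,x)$ and free surface $z=\eta:=b+h$, and it occupies the domain
\[
\mathcal D_t=\{x\in\Omega_t,\ b(x)<z<\eta(t,x)\},\qquad \Omega_t=\{h(t,\cdot)>0\}.
\]
The surface meets the bottom over the \emph{shoreline} $\Gamma_t=\partial\Omega_t$,
which is a second free boundary. For a flow with velocity potential $\phi$, the
dimensionless water wave equations are
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\mu\Delta_x\phi+\partial_z^2\phi=0 &&\text{in }\mathcal D_t,\\
&\partial_z\phi=\mu\nabla b\cdot\nabla_x\phi &&\text{on } z=b,\\
&\partial_t\eta+\nabla_x\phi\cdot\nabla\eta=\mu^{-1}\partial_z\phi &&\text{on } z=\eta,\\
&\partial_t\phi+\tfrac12|\nabla_x\phi|^2+\tfrac1{2\mu}(\partial_z\phi)^2+\eta=0&&\text{on } z=\eta .
\end{aligned}\right.
\end{equation}
Here $\sqrt\mu$ is the ratio of the vertical and horizontal length scales.
As $\mu\to0$, one formally obtains the shallow water system
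\begin{equation}\label{sw}
\left\{
\begin{aligned}
&\partial_th+\dv(hv)=0,\\
&\partial_tv+(v\cdot\nabla)v+\nabla h=-\nabla b .
\end{aligned}\right.
\end{equation}
For $b=0$ this is the compressible Euler system studied by Ifrim and Tataru
\cite{IT}, with $\kappa=1$ and $r=h$ in their notation. Dry land plays the role of
vacuum, and the \emph{physical vacuum} condition reads
\begin{equation}\label{pv}
c_s^2=h\approx \operatorname{dist}(x,\Gamma_t).
\end{equation}
For the water, it says that the contact angle with the bottom is of order $\sqrt\mu$.

The theory in \cite{IT} shows that \eqref{sw}, \eqref{pv} is a well-posed evolution.
It leaves open whether this evolution is the one selected by the underlying
fluid. The question is not a formality. The domain $\mathcal D_t$ has a moving
edge, where harmonic functions have limited regularity, and the edge collapses as
$\mu\to0$. Before comparing the two models, one has to construct solutions to
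\eqref{ww}, on a time interval which does not shrink with $\mu$.

We answer this question for potential flows. There are three conclusions:
\begin{enumerate}[label=\alph*)]
\item The system \eqref{ww} with a shoreline is \emph{locally well-posed, uniformly
for small $\mu$}.
\item Its solutions \emph{converge to the physical vacuum flow} at rate $O(\mu)$, up to
and including the shoreline, on every compact interval where that flow is smooth.
\item Every smooth approximate solution is \emph{stable}, with constants independent of $\mu$.
\end{enumerate}
No law of motion is imposed at the shoreline. The potential is only required to have
finite energy.

\subsection{The good variables}
We fix $b\in C^\infty(\R^d)$, a bounded open set $\Omega\subset\R^d$ with smooth
boundary, and an initial depth $h_0\in C^\infty(\overline\Omega)$ with
\[
h_0>0\ \text{ in }\Omega,\qquad h_0=0,\quad\nabla h_0\neq0\ \text{ on }\partial\Omega .
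\]
We label the surface particles by $y\in\overline\Omega$. A \emph{state} is a triple
$u=(X,q,\Psi)$ of functions of $y$. Here $X$ is the horizontal position of the
particle, $h_0q$ is the depth below it, and $\Psi$ is the value of the potential
there. As functions of $y$ we write
\[
h=h_0q,\quad B=b(X),\quad \eta=B+h,\quad J=\det\partial_yX,\quad
D=(\partial_yX)^{-T}\nabla_y .
\]
Thus $D$ is the Eulerian gradient. A state is \emph{$M$-nondegenerate} if
\[
q\ge M^{-1},\qquad J\ge M^{-1},\qquad |X(y)-X(y')|\ge M^{-1}|y-y'| .
\]
In particular \eqref{pv} holds, and the shoreline does not touch itself.

A state determines a fluid domain, and in it a unique finite energy solution $\phi$
of the first two equations in \eqref{ww} with surface value $\Psi$. We call $\phi$
the \emph{harmonic extension} of $\Psi$. Let $V$ and $w$ be the surface values of
$\nabla_x\phi$ and $\mu^{-1}\partial_z\phi$, and put $\theta=w-V\cdot DB$. The
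particles move according to $\partial_t(X,\eta)=(V,w)$, so \eqref{ww} becomes
\begin{equation}\label{main}
F_\mu(u):=\partial_tu-\cN_\mu(u)=0,\qquad
\cN_\mu(u)=\Big(V,\ \frac{\theta}{h_0},\ \frac12|V|^2+\frac\mu2w^2-\eta\Big).
\end{equation}
For potential flows, \eqref{sw} takes the same form, with $v\circ X=D\Psi$ and
\begin{equation}\label{N0}
\cN_0(u)=\Big(D\Psi,\ -q\,D\cdot D\Psi,\ \frac12|D\Psi|^2-\eta\Big).
\end{equation}
For functions of $(t,y)$, the symbol $C^k$ stands for
$C^k([0,T];C^k(\overline\Omega))$.

\subsection{The main results}
Below $s_0$ is an integer which depends only on $d$. Uniqueness is understood among
all nondegenerate solutions of class $C^{s_0}$.

\begin{theorem}[Uniform well-posedness]\label{t:lwp}
Let $d\ge1$, $s\ge s_0$ and $\psi_0\in C^\infty(\overline\Omega)$. There are
$T,\mu_0,C>0$ such that for $0<\mu\le\mu_0$ the system \eqref{main} has a unique
nondegenerate solution $u^\mu\in C^s$ on $[0,T]$ with
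$u^\mu(0)=(\mathrm{id},1,\psi_0)$. There is also a solution $u^0\in C^s$ of
$\partial_tu^0=\cN_0(u^0)$ with the same data, such that
\begin{equation}\label{rate}
\|u^\mu-u^0\|_{C^s}\le C\mu .
\end{equation}
\end{theorem}

The time of existence is in fact dictated by the limit problem. We call $(h,v)$ a
\emph{smooth physical vacuum solution} of \eqref{sw} on $[0,T]$ if the flow $X$ of $v$
is smooth on $[0,T]\times\overline\Omega$, and $X(t)$ is a diffeomorphism of
$\overline\Omega$ onto $\overline{\Omega}_t$ for every $t$.

\begin{theorem}[The physical vacuum limit]\label{t:limit}
Let $T>0$ be arbitrary. Let $(h,v)$ be a smooth physical vacuum solution of \eqref{sw}
on $[0,T]$ with data $(h_0,\nabla\psi_0)$, and let $u^0$ be its expression in the good
variables. For every $s\ge s_0$ there are $\mu_0,C>0$ such that, for
$0<\mu\le\mu_0$, the solution $u^\mu$ exists on all of $[0,T]$ and satisfies
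\eqref{rate} there.

In particular the two shorelines, parametrized by $\partial\Omega$, are $O(\mu)$ apart
in $C^s$. The horizontal velocity at every depth below $X^\mu(t,y)$ is
$v(t,X^0(t,y))+O(\mu)$.
\end{theorem}

For a flat bottom, \cite[Theorems 2 and 4]{IT} construct smooth physical vacuum
solutions and give a scale invariant criterion for their continuation. By
Theorem~\ref{t:limit}, that criterion also bounds from below the lifespan of the
water waves as $\mu\to0$.

Both theorems follow from a stability statement.

\begin{theorem}[Stability]\label{t:stab}
For every $s\ge s_0$ there is an integer $m$ such that, for all $M$ and $T_0$, there
are $\mu_0,\delta_0,C>0$ with the following property. Let $0<T\le T_0$ and
$0<\mu\le\mu_0$. Let $\underline u$ be $M$-nondegenerate on $[0,T]$, with
$\|\underline u\|_{C^{2m}}\le M$, and let $u_{in}$ be a state such that
\[
\delta:=\|F_\mu(\underline u)\|_{C^m}+\|u_{in}-\underline u(0)\|_{C^m}\le\delta_0 .
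\]
Then \eqref{main} has a unique nondegenerate solution $u$ on $[0,T]$ with
$u(0)=u_{in}$, and
\[
\|u-\underline u\|_{C^s}\le C\delta .
\]
\end{theorem}

If $\underline u$ is an exact solution, this gives Lipschitz dependence on the data,
including the initial position of the shoreline. If $\underline u$ comes from a higher
order model, with residual $O(\mu^n)$, it gives accuracy $O(\mu^n)$.

\begin{remark}
The velocity is Lipschitz up to the contact line, see Proposition~\ref{p:dir}. The
dependence of $\mu_0$ on $s$ is natural: in a wedge of angle $\omega$, harmonic
extensions generally have singularities of order $\pi/(2\omega)$.

The results have definite limits. They concern potential flows, they lose
derivatives, and they do not cover large contact angles. The limit produces only the
case $\kappa=1$ of the physical vacuum problem.
\end{remark}

\subsection{Historical comments}

\subsubsection{The physical vacuum}
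Local well-posedness in several dimensions is due to Coutand and Shkoller \cite{CS}
and to Jang and Masmoudi \cite{JM}. The low regularity Eulerian theory is due to
Ifrim and Tataru \cite{IT}. Boundaries which do not initially satisfy \eqref{pv} are
studied in \cite{JLM}. In the shallow water setting, explicit solutions with a moving
shoreline go back to Carrier and Greenspan \cite{CG} and Thacker \cite{Th}. Lannes
and M\'etivier \cite{LM} solved the shoreline problem for the shallow water and
Green--Naghdi systems when $d=1$. These works concern the reduced models, rather than
their relation to \eqref{ww}.

\subsubsection{The shallow water limit}
The limit $\mu\to0$ was justified for analytic data by Ovsjannikov \cite{Ov} and by
Kano and Nishida \cite{KaN}. For Sobolev data it was justified by Alvarez-Samaniego
and Lannes \cite{AL} and by Iguchi \cite{Ig}. All of these results assume a positive
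lower bound on the depth.

\subsubsection{Water waves with a contact line}
The closest work is that of de Poyferr\'e \cite{dP}. He proved a priori estimates
for small contact angles, in all dimensions and at a fixed depth scale, but that paper
does not construct solutions. Ming and Wang \cite{MW} proved local well-posedness
for a two dimensional fluid with surface tension and a dissipative law at the contact
point. Right angles at vertical walls can be treated by reflection \cite{ABZ}. We are
not aware of an earlier existence theorem for \eqref{ww} with a shoreline when
$d\ge2$, or of an earlier proof of the limit with a shoreline in any dimension.

\subsubsection{Methods}
Nash--Moser iteration was applied to water waves by Lannes \cite{La} and Lindblad
\cite{Li}, and to physical vacuum problems by Makino \cite{Ma}. We use it with an
approximate inverse, as in \cite{Ze}. Our linearized variables are Alinhac's good
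unknowns \cite{Al}, in the form used in \cite{La}. Recovering spatial regularity from
time derivatives through an elliptic operator follows \cite{CS,IT}.
Lemma~\ref{l:strip} adapts the method of Kohn and Nirenberg \cite{KN} for degenerate
elliptic equations. Apart from textbook facts, the only result used without proof is
a theorem of Baouendi and Goulaouic \cite{BG}, stated in Section~\ref{s:ell}.

\subsection{An outline of the paper}

\subsubsection{Function spaces}
We map the fluid onto $\Omega\times(0,1)$, sending vertical segments to vertical
segments. Section~\ref{s:spaces} introduces weighted spaces there, together with norms
depending on a frequency parameter.

\subsubsection{Elliptic estimates}
Section~\ref{s:ell} is the core of the paper. The vertical average of a potential
obeys the physical vacuum operator $\dv(h\nabla)$. The remainder obeys a degenerate
elliptic equation, for which a Poincar\'e inequality across the thin layer makes all
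commutators at the edge small. The two equations are coupled only at order $\sqrt\mu$.
This gives regularity up to the edge, uniformly in $\mu$.

\subsubsection{The linearized equations}
In Section~\ref{s:lin} we reduce the linearized problem to a wave equation driven by
the Dirichlet--Neumann operator. Formally, as $\mu\to0$, its energy becomes the
linearized energy of \cite{IT}, and its spatial part becomes their operator $L_1$.

\subsubsection{The nonlinear problem}
Section~\ref{s:diff} contains the difference bound and the uniqueness proof. We
construct solutions in Section~\ref{s:exist}, and pass to the limit in
Section~\ref{s:limit}.

\section{Function spaces}\label{s:spaces}

Throughout, $0<\mu\le1$ and $T\le T_0$. Implicit constants may depend on
$d,\Omega,h_0,b,T_0,M$ and on the indices of the norms. They never depend on $\mu$,
on $T$, or on the parameter $\Lambda$ below. The phrase ``$\mu$ is small'' means that
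$\mu$ is below a constant of this kind. From now on $\nabla=\nabla_y$.

\subsection{Weighted spaces on the strip}
Let $\cS=\Omega\times(0,1)$, with variables $(y,\sigma)$. On $\cS$ we write $H^j$ for
$L^2((0,1);H^j(\Omega))$, so only $y$ derivatives are counted. Set
\[
\overline U=\int_0^1U\,d\sigma,\qquad U|_1=U|_{\sigma=1},\qquad
\nm U=\big(\mu^{-\frac12}\partial_\sigma U,\ h_0\nabla U,\ U\big).
\]
Let $\cW=\{U:\nm U\in L^2(\cS)\}$, with the closed subspaces
$\cW_D=\{U|_1=0\}$ and $\cW_N=\{\overline U=0\}$. In both subspaces we have the
Poincar\'e inequality
\begin{equation}\label{poinc}
\|U\|_{L^2}\le\|\partial_\sigma U\|_{L^2}\le\sqrt\mu\,\|\nm U\|_{L^2}.
\end{equation}
The \emph{energy space} $\cE\subset\cW$ consists of those $U\in L^2(\cS)$ for which
\begin{equation}\label{energy}
\int_{\cS}\Big(\frac{|\partial_\sigma U|^2}{\mu h_0}+h_0|\nabla U|^2\Big)\,dy\,d\sigma<\infty .
\end{equation}
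It is the direct sum of $\overline\cE$, the functions independent of $\sigma$, and
$\widetilde\cE=\cE\cap\cW_N$. By a \emph{test function} we mean an element of
$C_c^\infty(\Omega;H^1(0,1))$.

\begin{lemma}\label{l:dense}
In each of $\cW_D$, $\cW_N$, $\cE$ and $\overline\cE$, the test functions belonging to
that space are dense.
\end{lemma}

\begin{proof}
Let $\kappa_\varepsilon$ equal $0$ for $h_0\le\varepsilon^2$, equal $1$ for
$h_0\ge\varepsilon$, and be affine in $\log h_0$ in between. Then
$h_0|\nabla\kappa_\varepsilon|\to0$ uniformly and
$\int h_0|\nabla\kappa_\varepsilon|^2\to0$. Hence $\kappa_\varepsilon U\to U$ in $\cW$,
and also in $\cE$ if $U\in\cE$ is bounded. Bounded functions are dense in $\cE$ and
$\overline\cE$ by truncation. It remains to mollify in $y$.
\end{proof}

\subsection{Norms with a frequency parameter}
For $\Lambda\ge1$ and integers $j,k,r\ge0$ define
\[
\|f\|_{j,r}=\sum_{|\alpha|\le j}\Lambda^{-(|\alpha|-r)_+}\|\partial_y^\alpha f\|_{L^2},
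\qquad
|f|_{k,r}=\max_{i,|\alpha|\le k}\Lambda^{-\frac12(i-r)_+-(|\alpha|-r)_+}
\|\partial_t^i\partial_y^\alpha f\|_{L^\infty}.
\]
The first norm is taken at a fixed time. When the second is used at a fixed time, only
$i=0$ occurs. We omit $r$ when it is zero. Thus the first $r$ derivatives are free,
and after that $\partial_y$ costs $\Lambda$ while $\partial_t$ costs $\Lambda^{1/2}$.

These norms decrease as $\Lambda$ grows, and increase with $r$. Since
$(a-r)_++(a'-r)_+\le(a+a'-r)_+$, the Leibniz rule gives
\[
|fg|_{k,r}\lesssim|f|_{k,r}|g|_{k,r},\qquad \|fg\|_{j,r}\lesssim|f|_{j,r}\|g\|_{j,r}.
\]
For the same reason, composition with a smooth function preserves bounds in
$|\cdot|_{k,r}$. We also have
\begin{equation}\label{rules}
|\partial_{t,y} f|_{k,r}\lesssim|f|_{k+1,r+1},\qquad |f|_{k,r}\le\Lambda^{2r}|f|_k,
\qquad |f|_{r,r}=\|f\|_{C^r}.
\end{equation}
At fixed time, Sobolev's embedding on $\Omega$ gives $|f|_{j,r}\lesssim\|f\|_{j+d,r+d}$.
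Finally, Taylor's formula in the normal direction gives
\begin{equation}\label{divide}
|f/h_0|_{k,r}\lesssim|f|_{k+1,r+1}\qquad\text{if } f=0\text{ on }\partial\Omega .
\end{equation}

\subsection{Interpolation and regularization}
A function $f\in C^k$ is \emph{flat} if its extension by zero to $t<0$ is still of class
$C^k$. The rescaled domains $(-\infty,\Lambda^{1/2}T]\times\Lambda\Omega$ satisfy a
uniform cone condition. The Landau--Kolmogorov inequality therefore gives, for flat $f$,
\begin{equation}\label{interp}
|f|_k\lesssim|f|_0^{1-2k/K}\,|f|_K^{2k/K},\qquad K\ge2k .
\end{equation}

Given $k$, we define a regularization $P_\Lambda f$ of a flat function as follows.
Extend $f$ to $y\in\R^d$ by an operator which is bounded on every $C^j$, and by zero to
$t<0$. Then convolve with $\Lambda^{1/2}\rho_0(\Lambda^{1/2}t)\,\Lambda^d\rho(\Lambda y)$.
Here $\rho_0\in C_c^\infty(0,1)$ and $\rho\in C_c^\infty(\R^d)$ have integral one and
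vanishing moments of orders $1,\dots,k$. Only past values of $f$ are used, so
$P_\Lambda f$ is defined for $t\le T$, is smooth, and vanishes for $t\le0$. For
$r\le k$, any $K$, and $\Lambda'\ge\Lambda$, we have
\begin{equation}\label{smooth}
|P_\Lambda f|_{K,r}\lesssim\|f\|_{C^r},\qquad
\|f-P_{\Lambda'}f\|_{C^r}\lesssim\Lambda^{2r}(\Lambda/\Lambda')^{\frac{k-r}2}|f|_k ,
\end{equation}
where the norms $|\cdot|$ have parameter $\Lambda$. For the first bound, place the
excess derivatives on the kernel. For the second, use Taylor's formula separately in
$t$ and in $y$.

\section{Elliptic estimates up to the shoreline}\label{s:ell}

\subsection{The Dirichlet form}
Given an $M$-nondegenerate state, we parametrize the fluid by $x=X(y)$,
$z=B+\sigma h$, with $(y,\sigma)\in\cS$. Then
\[
\partial_z=h^{-1}\partial_\sigma,\qquad \nabla_x=h^{-1}Z,\qquad
Z=hD-\beta\,\partial_\sigma,\qquad \beta=DB+\sigma Dh .
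\]
The operator $D$ is skew-adjoint for the measure $J\,dy$. The Dirichlet form is
\begin{equation}\label{Q}Q(U,\chi)=\int_{\cS}\big(\mu^{-1}\partial_\sigma U\,\partial_\sigma\chi+ZU\cdot Z\chi\big)\frac Jh\,dy\,d\sigma .
\end{equation}
If $\nm U=\xi=(\xi_1,\xi_2,\xi_3)$, then
$ZU=q(\partial_yX)^{-T}\xi_2-\sqrt\mu\,\beta\xi_1$. Hence $Q(U,U)$ is comparable to
\eqref{energy}, and
\begin{equation}\label{QtoW}
\|\nm U\|_{L^2}^2\lesssim Q(U,U)+\|U|_1\|_{L^2}^2 .
\end{equation}
Since $Z(h_0\chi)=h_0(Z\chi+q\chi Dh_0)$, testing with $h_0\chi$ removes the singular
weight:
\begin{equation}\label{QA}
Q(U,h_0\chi)=\int_{\cS}\bA\,\nm U\cdot\nm\chi .
\end{equation}
The matrix $\bA$ is a smooth function of $(y,\sigma,\sqrt\mu,u,\nabla u)$. After
enlarging $M$, it satisfies
\begin{equation}\label{gard}
\bA\xi\cdot\xi\ge M^{-1}|\xi|^2-M\xi_3^2 .
\end{equation}

The next lemma holds for any matrix with this property, and in particular for $\bA^T$.
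Note that it uses ordinary $y$ derivatives, with no weight at $\partial\Omega$.

\begin{lemma}\label{l:strip}
Let $\bA$ satisfy \eqref{gard} and $|\bA|_{j,r}\le M$. Let $\mu$ be small, and let
$\cW_*$ be $\cW_D$ or $\cW_N$. For $\bff\in H^j$ there is a unique $\Theta\in\cW_*$ with
\begin{equation}\label{strip}
\int_{\cS}(\bA\nm\Theta-\bff)\cdot\nm\chi=0
\qquad\text{for all test functions }\chi\in\cW_* ,
\end{equation}
and it satisfies $\|\nm\Theta\|_{j,r}\lesssim\|\bff\|_{j,r}$.
\end{lemma}

\begin{proof}
By \eqref{gard} and \eqref{poinc}, the form is coercive on $\cW_*$ for small $\mu$.
Together with Lemma~\ref{l:dense}, this gives existence, uniqueness and the case $j=0$.

Assume for now that $\nm\Theta\in H^j$, and put
$\mathbf E=(E_1,E_2,E_3)=\bA\nm\Theta-\bff$. Let $|\alpha|=l\le j$, and replace $\chi$
by $(-\partial_y)^\alpha\chi$ in \eqref{strip}. This gives
\[
\int\partial^\alpha\mathbf E\cdot\nm\chi=\int\dv\big([\partial^\alpha,h_0]E_2\big)\,\chi .
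\]
By \eqref{poinc}, the right side is $O(\sqrt\mu\,\|\mathbf E\|_{H^l}\|\nm\chi\|_{L^2})$.
Again by \eqref{poinc},
\[
\|\partial^\alpha\nm\Theta-\nm\partial^\alpha\Theta\|_{L^2}\lesssim\|\Theta\|_{H^l}
\lesssim\sqrt\mu\,\|\nm\Theta\|_{H^l}.
\]
By density we may take $\chi=\partial^\alpha\Theta\in\cW_*$. Coercivity then yields
\begin{equation}\label{strip-top}
\|\partial^\alpha\nm\Theta\|_{L^2}\lesssim\|\partial^\alpha\bff\|_{L^2}
+\|[\partial^\alpha,\bA]\nm\Theta\|_{L^2}
+\sqrt\mu\,\big(\|\mathbf E\|_{H^l}+\|\nm\Theta\|_{H^l}\big).
\end{equation}
Multiplying by $\Lambda^{-(l-r)_+}$ and summing, we obtain
\[
\|\nm\Theta\|_{l,r}\lesssim\|\bff\|_{l,r}+\|\nm\Theta\|_{l-1,r}+\sqrt\mu\,\|\nm\Theta\|_{l,r}.
\]
We absorb the last term, and the estimate follows by induction on $l$.

It remains to prove that $\nm\Theta\in H^j$. Place $\overline\Omega$ in a large torus.
Extend $h_0$ smoothly, with no sign condition, and extend $\bff$ in $H^j$. Extend $\bA$
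in $C^j$, keeping \eqref{gard} and the sup bound with $2M$ in place of $M$. Add
$\varepsilon\int\nabla\Theta\cdot\nabla\chi$ to the form. The new problem is uniformly
elliptic, and its solution has $j$ more derivatives in $y$, by difference quotients.
The added term commutes with $\partial^\alpha$ and has a favorable sign, so
\eqref{strip-top} holds uniformly in $\varepsilon$. The terms of order $l$ that must be
absorbed involve only the sup norm of $\bA$. Hence the smallness required of $\mu$ does
not depend on the higher derivatives of the extension. A weak limit as
$\varepsilon\to0$ has $\nm\Theta\in H^j$. Its restriction to $\cS$ solves \eqref{strip},
and by uniqueness it is our solution.
\end{proof}

We write $\nm\Theta=\cK(\bA)\bff$. Uniqueness gives the identity
\begin{equation}\label{resolvent}
\cK(\bA_1)-\cK(\bA_2)=\cK(\bA_1)(\bA_2-\bA_1)\cK(\bA_2).
\end{equation}
Thus $\cK$ depends smoothly on $\bA$, with bounds independent of $\mu$, and
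$\partial_t\cK=-\cK(\partial_t\bA)\cK$. If $\bA$ depends on time and $|\bA|_{j,r}\le M$,
it follows that for $i\le j$ the operator norm of $\partial_t^i\cK$ in
$\|\cdot\|_{j,r}$ is $O(\Lambda^{(i-r)_+/2})$.

\subsection{The harmonic extension}
We seek the harmonic extension of a function $\varphi(y)$ in the form
\[
U=\varphi+\mu h_0\Theta,\qquad\Theta\in\cW_D .
\]
For a test function $\chi\in\cW_D$, integration by parts in $y$ and $\sigma$ gives
\[
Q(\varphi,\chi)=\int JD\varphi\cdot Z\chi=-\int f\,\partial_\sigma\chi,\qquad
f=J\big(\beta\cdot D\varphi-\sigma D\cdot(hD\varphi)\big).
\]
By \eqref{QA} and the symmetry of $Q$, the equation $Q(U,\chi)=0$ is solved by
\begin{equation}\label{Theta}
\sqrt\mu\,\nm\Theta=\cK(\bA^T)(f,0,0).
\end{equation}
The first component on the left is $\partial_\sigma\Theta$. So $\partial_\sigma\Theta$
and $\Theta$ are bounded uniformly in $\mu$. The resulting $U$ belongs to $\cE$. It is
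the only finite energy extension, because the difference of two such extensions lies
in $\cW_D$ and solves \eqref{strip} with $\bff=0$.

The vertical and horizontal velocities are
\begin{equation}\label{vel}
W:=\mu^{-1}\partial_z\phi=q^{-1}\partial_\sigma\Theta,\qquad
\bV:=\nabla_x\phi=D\varphi+\mu\big(D(h_0\Theta)-\beta W\big).
\end{equation}
In these terms
$Q(U,\chi)=\int[(W-\beta\cdot\bV)\partial_\sigma\chi+h\bV\cdot D\chi]J$. The equation
and the bottom condition therefore combine into
\begin{equation}\label{flux}
W-\beta\cdot\bV=-\int_0^\sigma D\cdot(h\bV)\,d\sigma' .
\end{equation}
We write $V[\varphi]$, $w[\varphi]$ and $\theta[\varphi]=w[\varphi]-V[\varphi]\cdot DB$
for the surface values. The \emph{Dirichlet--Neumann operator} is
\begin{equation}\label{G}
G\varphi:=w[\varphi]-D\eta\cdot V[\varphi]=-D\cdot(h\overline\bV).
\end{equation}
It satisfies $Q(U,\chi)=\int_\Omega J\,G\varphi\,\chi|_1\,dy$ for test functions $\chi$.
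Since $\Theta|_1=0$, we also have
\begin{equation}\label{Vw}
V[\varphi]=D\varphi-\mu\, w[\varphi]D\eta,\qquad
w[\varphi]=\frac{G\varphi+D\eta\cdot D\varphi}{1+\mu|D\eta|^2}.
\end{equation}
Finally, differentiating \eqref{flux} in $\sigma$ and using
$\partial_z\bV=\mu\nabla_xW$, we obtain
\begin{equation}\label{dz}
\partial_zW=\frac{\mu\beta\cdot DW-D\cdot\bV}{1+\mu|\beta|^2},\qquad
\partial_z\bV=\mu\,(DW-\beta\,\partial_zW).
\end{equation}

\begin{proposition}\label{p:dir}
There is an integer $r_0=r_0(d)\ge2$ such that the following holds for all $k,r\ge0$,
all $M$-nondegenerate states, and small $\mu$.
\begin{enumerate}[label=\alph*)]
\item On the set $\|u\|_{C^{r_0}}\le M$, the functions $\Theta,\bV,W\in C^3(\overline\cS)$
are bounded, and they depend smoothly on $u$ and on $\varphi\in C^{r_0}$. The velocity is
Lipschitz in $(x,z)$. For $y\in\partial\Omega$ it is independent of $\sigma$, and
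$\theta[\varphi]=0$ there.
\item If $|u|_{k+r_0,r+r_0}\le M$, then
\[
\big|\big(V[\varphi],\,w[\varphi],\,\theta[\varphi]/h_0\big)\big|_{k,r}
\lesssim|\varphi|_{k+r_0,r+r_0}.
\]
\item On the set $\|u\|_{C^{k+r_0}}\le M$, the map
$u\mapsto\cN_\mu(u)\in C^k(\overline\Omega)$ is smooth. Each of its derivatives is
bounded uniformly in $\mu$, and $\cN_\mu-\cN_0=O(\mu)$. The same holds for functions of
$(t,y)$ in the $C^k$ norms.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{l:strip}, \eqref{resolvent} and \eqref{Theta} bound $\partial_\sigma\Theta$
and $\Theta$ in $\|\cdot\|_{j,r}$, at the cost of two derivatives of $u$ and $\varphi$.
They also give the corresponding bounds for time derivatives, and for derivatives with
respect to $u$.

Inserting \eqref{vel} into \eqref{flux} gives
\[
(1+\mu|\beta|^2)W=\beta\cdot D(\varphi+\mu h_0\Theta)-\int_0^\sigma D\cdot(h\bV)\,d\sigma' .
\]
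So each further $\sigma$ derivative costs a fixed number of $y$ derivatives. With
Sobolev's embedding, this proves the first assertion in a). The right sides in
\eqref{dz} are then bounded, and $\nabla_x=D-\beta\partial_z$, so the velocity is
Lipschitz. Moreover $\partial_\sigma(\bV,W)=h\,\partial_z(\bV,W)$ vanishes over
$\partial\Omega$. There $W-\bV\cdot DB$ is independent of $\sigma$, and it is zero at
$\sigma=0$ by \eqref{flux}. Hence $\theta[\varphi]=0$ on $\partial\Omega$.

The formulas \eqref{vel}, \eqref{G} and \eqref{Vw} express the surface values through
$\sigma$ averages of $\Theta$, $\partial_\sigma\Theta$ and at most two of their $y$
derivatives. Sobolev's embedding and \eqref{divide} now give b), as well as the
smoothness in c). The same formulas show that
\[
G\Psi=-D\cdot(hD\Psi)+O(\mu),\qquad V=D\Psi+O(\mu),\qquad
\theta=-h\,D\cdot D\Psi+O(\mu).
\]
The last error vanishes on $\partial\Omega$, so it may be divided by $h_0$. This gives
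$\cN_\mu-\cN_0=O(\mu)$.
\end{proof}

\subsection{The physical vacuum operator}
For a symmetric positive definite matrix $A(y)$ put
\[
L_AY=-\dv(h_0A\nabla Y)+Y,\qquad
\mathcal X^{j+1}=\{Y\in H^{j+1}(\Omega):h_0\nabla Y\in H^{j+1}(\Omega)\}.
\]
We use the following theorem of Baouendi and Goulaouic \cite{BG}:
\begin{quote}
\emph{If $A\in C^\infty(\overline\Omega)$, $Y\in\overline\cE$ and
$\dv(h_0A\nabla Y)\in H^j(\Omega)$, with $j\ge0$, then $Y\in H^{j+1}(\Omega)$ and
$h_0Y\in H^{j+2}(\Omega)$.}
\end{quote}
By the Lax--Milgram lemma, Lemma~\ref{l:dense} and induction on $j$, the operator
$L_A:\mathcal X^{j+1}\to H^j$ is then an isomorphism. We need this only for constant
$A$. The dependence on the coefficients is handled by the next lemma.

\begin{lemma}\label{l:scalar}
Let $A\ge M^{-1}$ and $|A|_{j+1,1}\le M$. If $Y\in\overline\cE$ and $L_AY=f\in H^j$,
then $Y\in\mathcal X^{j+1}$ and
\[
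\|\nm Y\|_{j+1}\lesssim\Lambda^{-1}\|f\|_j+\|\nm Y\|_0 .
\]
\end{lemma}

\begin{proof}
Suppose first that $Y\in\mathcal X^{j+1}$. Take a partition of unity $\{\chi_a\}$ with
bounded overlap, on balls of radius $\varrho$. Let $A_a$ be a value of $A$ in the $a$-th
ball. Then
\[
L_{A_a}(\chi_aY)=\chi_af+\dv\big(\chi_a(A-A_a)h_0\nabla Y\big)
-\nabla\chi_a\cdot Ah_0\nabla Y-\dv(h_0YA_a\nabla\chi_a).
\]
The last two terms are linear in $\nm Y$ and contain none of its derivatives. The
matrices $A_a$ lie in a compact set, so the inverses of $L_{A_a}$ are uniformly bounded.
Also $|A-A_a|\lesssim\varrho$ on the support of $\chi_a$. For $l\le j$, square summation
in $a$ gives
\[
\|\nm Y\|_{H^{l+1}}\le C\varrho\|\nm Y\|_{H^{l+1}}
+C_\varrho\big(\|f\|_{H^l}+\Lambda^{l+1}\|\nm Y\|_l\big).
\]
Fix $\varrho$ small, multiply by $\Lambda^{-l-1}$, and induct on $l$. This proves the
estimate.

We also have the energy bound $\|\nm Y\|_0\lesssim\|f\|_0$. Both bounds hold uniformly
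along the segment from the identity matrix to $A$. By the method of continuity,
$L_A:\mathcal X^{j+1}\to H^j$ is onto. Since $L_A$ is injective on $\overline\cE$ by
Lemma~\ref{l:dense}, the regularity assertion follows.
\end{proof}

\subsection{The Neumann problem}
The following gain of one derivative converts time regularity into spatial regularity.

\begin{proposition}\label{p:neu}
Let $u$ be $M$-nondegenerate with $|u|_{j+2,2}\le M$, and let $\mu$ be small. Suppose
that $U\in\cE$, $f\in H^j(\Omega)$ and $\bff\in H^{j+1}$ satisfy
\begin{equation}\label{neu}
\begin{aligned}
Q(U,\chi)&=\int_\Omega f\chi &&\text{for }\chi\in C_c^\infty(\Omega),\\
Q(U,h_0\chi)&=\int_{\cS}\bff\cdot\nm\chi&&\text{for test functions }\chi\in\cW_N .
\end{aligned}
\end{equation}
Then $\nm U\in H^{j+1}$, and
\[
\|\nm U\|_{j+1}\lesssim\Lambda^{-1}\|f\|_j+\|\bff\|_{j+1}+\|\nm U\|_0 .
\]
\end{proposition}

\begin{proof}
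By induction on $j$, we may assume that $\nm U\in H^j$ and allow $\|\nm U\|_j$ on the
right. For $Y,Y'\in\overline\cE$ we have
\[
Q(Y,Y')=\int_\Omega h_0A\nabla Y\cdot\nabla Y',\qquad
A=qJ(\partial_yX)^{-1}(\partial_yX)^{-T}.
\]
Since $J$, $h$ and $D$ do not depend on $\sigma$, the leading term in the coupling between
$Y\in\overline\cE$ and $\Theta\in\widetilde\cE$ integrates to zero. What remains is
\begin{equation}\label{couple}
Q(Y,\Theta)=-\int_{\cS}J\,\beta\cdot DY\,\partial_\sigma\Theta
=O\big(\sqrt\mu\;Q(Y,Y)^{\frac12}Q(\Theta,\Theta)^{\frac12}\big).
\end{equation}

We approximate $U$ by solving alternately in the two subspaces. Put $\Theta_0=0$. Define
$Y_n\in\overline\cE$ and $\Theta_{n+1}\in\widetilde\cE$, by the Lax--Milgram lemma, through
\begin{align*}
Q(Y_n+\Theta_n-U,\chi)+\int_\Omega(Y_n-\overline U)\chi&=0,&&\chi\in\overline\cE,\\
Q(Y_n+\Theta_{n+1}-U,\chi)&=0,&&\chi\in\widetilde\cE .
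\end{align*}
By \eqref{couple}, each half step multiplies the energy norm of the error by
$O(\sqrt\mu)$. Hence $Y_n\to\overline U$ and $Y_n+\Theta_n\to U$ in $\cE$.

By \eqref{neu} and \eqref{couple}, the first equation implies
\[
L_AY_n=f+\overline U-\dv\big(J(\partial_yX)^{-1}\overline{\beta\,\partial_\sigma\Theta_n}\,\big).
\]
Lemma~\ref{l:scalar} therefore gives
\[
\|\nm Y_n\|_{j+1}\lesssim\Lambda^{-1}\|f+\overline U\|_j+\sqrt\mu\,\|\nm\Theta_n\|_{j+1}+\|\nm Y_n\|_0 .
\]
The second equation, tested with $h_0\chi$, is \eqref{strip} in $\cW_N$ with source
$\bff+(\sqrt\mu\,Jh_0\,\beta\cdot DY_n,0,0)$. Lemma~\ref{l:strip} gives
\[
\|\nm\Theta_{n+1}\|_{j+1}\lesssim\|\bff\|_{j+1}+\sqrt\mu\,\|\nm Y_n\|_{j+1}.
\]
Thus all the iterates are regular, and for small $\mu$ they are bounded in these norms.
Taking the upper limit in $n$ and using weak lower semicontinuity, we obtain the result.
\end{proof}

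Boundary data fit into this framework as follows.

\begin{lemma}\label{l:bdry}
If $\nm R\in H^j$, then the functional $\chi\mapsto\int_\Omega(R\chi)|_1\,dy$ has the form
of the right sides in \eqref{neu}, with
\[
\Lambda^{-1}\|f\|_j+\|\bff\|_{j+1}\lesssim\Lambda^{-1}\|\nm R\|_j+\|\nm R\|_0 .
\]
\end{lemma}

\begin{proof}
We take $f=R|_1$. Next, with $R'=\partial_\sigma(\sigma R)$,
\[
\int_\Omega h_0(R\chi)|_1=\int_{\cS}\sigma h_0R\,\partial_\sigma\chi+\int_{\cS}h_0R'\chi .
\]
The first term has the required form, because $\nabla(h_0R)$ is linear in $\nm R$. For the
second, extend $R'$ to $y\in\R^d$ and put $R''=(1-\Delta_y)^{-1}R'$. Then
\[
\int h_0R'\chi=\int\nabla R''\cdot h_0\nabla\chi+(h_0R''+\nabla R''\cdot\nabla h_0)\chi .
\]
Since $\|R''\|_{H^{l+2}}\lesssim\|R'\|_{H^l}$ for $0\le l\le j$, we have
$\|(R'',\nabla R'')\|_{j+1}\lesssim\|R'\|_0+\Lambda^{-1}\|R'\|_j$.
\end{proof}

\section{The linearized equations}\label{s:lin}

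In this section we write $F=F_\mu$ and set $r_1=2r_0+d+3$. The state $u$ is
$M$-nondegenerate with $\|u\|_{C^{r_1}}\le M$, and $\mu$ is small. We do not assume that
$u$ is a solution.

\subsection{The good unknowns}
Let $\dot u=(\dot X,\dot q,\dot\Psi)\in C^{r_1}$ be a variation of $u$. Dots will always
denote variations. Then $\dot\eta=DB\cdot\dot X+h_0\dot q$, and we set
\begin{equation}\label{good}
\zeta=\dot\eta-D\eta\cdot\dot X=h_0\dot q-Dh\cdot\dot X,\qquad
\varphi=\dot\Psi-V\cdot\dot X-\mu w\dot\eta .
\end{equation}
Let $(n,n_0)$ be the surface values of $\partial_z(\bV,W)$ for the extension of $\Psi$.
By \eqref{dz}, they are first order differential expressions in $u,V,w$, and
\begin{equation}\label{n}
n_0-D\eta\cdot n=-D\cdot V .
\end{equation}

\begin{lemma}\label{l:shape}
We have
\begin{equation}\label{shape}
\dot V=V[\varphi]+(\dot X\cdot D)V+\zeta n,\qquad
\dot w=w[\varphi]+\dot X\cdot Dw+\zeta n_0 .
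\end{equation}
The first two components of $\cN_\mu'(u)\dot u$ are
\begin{equation}\label{Mdef}
\big(V[\varphi],\ \theta[\varphi]/h_0\big)+\mathcal M\,(\dot X,\dot q),
\end{equation}
where $\mathcal M$ is a matrix valued function. If $|u|_{k+r_0+2,r_0+2}\le M$, then
$|\mathcal M|_k\lesssim1$.
\end{lemma}

\begin{proof}
Let $\dot\phi$ be the variation of the potential at a fixed point $(x,z)$. The bottom does
not move, so $\dot\phi$ satisfies the first two equations in \eqref{ww}. On the strip,
\[
\dot\phi=\dot\Psi+\mu h_0\dot\Theta-\bV\cdot\dot X-\mu W(DB\cdot\dot X+\sigma h_0\dot q).
\]
By Proposition~\ref{p:dir} a), this function is in $C^3(\overline\cS)$ and is independent of
$\sigma$ over $\partial\Omega$. Hence it belongs to $\cE$. Its surface value is $\varphi$,
so it is the harmonic extension of $\varphi$. The surface point is displaced by the vector
\[
\dot X\cdot\nabla_x+\dot\eta\,\partial_z=\dot X\cdot(\nabla_x+D\eta\,\partial_z)+\zeta\partial_z .
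\]
The chain rule now gives \eqref{shape}.

With $\ell=n_0-n\cdot DB$, it follows that
\[
\dot\theta=\theta[\varphi]+(D\theta-\ell Dh)\cdot\dot X+h_0\ell\dot q .
\]
Both $\dot\theta$ and $\theta[\varphi]$ vanish on $\partial\Omega$, and $\dot X$ is
arbitrary. Hence $D\theta-\ell Dh$ vanishes on $\partial\Omega$ as well, and we may divide
by $h_0$. The bound on $\mathcal M$ follows from Proposition~\ref{p:dir} b) and
\eqref{divide}.
\end{proof}

Let $\mathfrak a=1+\mu\partial_tw$ be the Taylor coefficient. For small $\mu$ we have
$\frac12\le\mathfrak a\le2$. Given $f=(f_X,f_q,f_\Psi)$, define
\begin{equation}\label{f12}
f_\eta=DB\cdot f_X+h_0f_q,\qquad f_1=f_\eta-D\eta\cdot f_X,\qquad
f_2=f_\Psi-V\cdot f_X-\mu wf_\eta .
\end{equation}
We write $\equiv$ for equality up to terms bounded by
$C\|F(u)\|_{C^1}\|\dot u\|_{L^\infty}$.

\begin{lemma}\label{l:reduce}
If $f=F'(u)\dot u$, then
\begin{equation}\label{reduced}
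\partial_t(J\zeta)\equiv J(G\varphi+f_1),\qquad \partial_t\varphi+\mathfrak a\zeta\equiv f_2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $F(u)=(F_X,F_q,F_\Psi)$ and $F_\eta:=\partial_t\eta-w=DB\cdot F_X+h_0F_q$. Then
\[
\partial_t\dot X=\dot V+f_X,\qquad \partial_t\dot\eta\equiv\dot w+f_\eta,\qquad
\partial_t\dot\Psi=V\cdot\dot V+\mu w\dot w-\dot\eta+f_\Psi .
\]
The commutation rule $\partial_tD_i=D_i\partial_t-(D_i\partial_tX^j)D_j$ gives
\[
\dot X\cdot\partial_tD\eta\equiv\dot X\cdot Dw-D\eta\cdot(\dot X\cdot D)V .
\]
Using \eqref{shape}, \eqref{G} and \eqref{n}, we obtain
$\partial_t\zeta\equiv G\varphi-\zeta D\cdot V+f_1$. Since
$\partial_tJ=JD\cdot(V+F_X)$, this is the first relation.

Differentiating $\varphi$ directly gives
\[
\partial_t\varphi\equiv f_2-\mathfrak a\dot\eta-\partial_tV\cdot\dot X
=f_2-\mathfrak a\zeta-(\partial_tV+\mathfrak aD\eta)\cdot\dot X .
\]
Finally, differentiating $D\Psi=V+\mu wD\eta$ in time gives
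\[
\partial_tV+\mathfrak aD\eta=DF_\Psi-V_jDF_X^j-\mu wDF_\eta .
\]
This proves the second relation.
\end{proof}

\subsection{Energy estimates and well-posedness}
Put $\nu=J/\mathfrak a$. Eliminating $\zeta$ from \eqref{reduced} leads to the wave equation
\begin{equation}\label{wave}
\partial_t(\nu\partial_t\varphi)+JG\varphi=g .
\end{equation}

\begin{proposition}\label{p:wave}
For each $k$ there is $k'$ with the following property. If $|u|_{k',r_1}\le M$, $\mu$ is
small, and $g\in C^{k'}$ is flat, then \eqref{wave} has a flat solution $\varphi\in C^k$ with
\[
|\varphi|_k\lesssim\Lambda^{d+1}|g|_{k'} .
\]
Flat solutions of class $C^{r_0+2}$ are unique.
\end{proposition}

It is essential that the power of $\Lambda$ does not depend on $k$.

\begin{proof}
Let $\mathfrak m(U,\chi)=\int_\Omega\nu\,(U\chi)|_1\,dy$. We solve
\begin{equation}\label{weak}
\frac d{dt}\mathfrak m(\partial_tU,\chi)+Q(U,\chi)=\int_\Omega g\,\chi|_1\,dy,\qquad\chi\in\cE ,
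\end{equation}
with $U=0$ for $t\le0$. Throughout, $k'$ is large compared with the other indices.

\medskip
\emph{a) Time derivatives.} Let $Q^{(l)}$ and $\mathfrak m^{(l)}$ be the time derivatives of the
two forms. The singular weight $h_0^{-1}$ in \eqref{Q} does not depend on time. Hence, for
$l\ge1$,
\begin{equation}\label{forms}
|Q^{(l)}(U,\chi)|\lesssim\Lambda^{\frac{l-1}2}Q(U,U)^{\frac12}Q(\chi,\chi)^{\frac12},
\end{equation}
uniformly in $\mu$. By Proposition~\ref{p:dir} b), the same bound holds with $\mathfrak m$ in
place of $Q$.

Put $U_i=\partial_t^iU$ and
$e_i^2=\Lambda^{-i}\big(\mathfrak m(U_{i+1},U_{i+1})+Q(U_i,U_i)\big)$. Differentiating
\eqref{weak} $i$ times gives
\[
\begin{split}
\mathfrak m(U_{i+2},\chi)+Q(U_i,\chi)=\int\partial_t^ig\,\chi|_1
&-\sum_{l=1}^{i+1}\binom{i+1}l\mathfrak m^{(l)}(U_{i+2-l},\chi)\\
&-\sum_{l=1}^i\binom ilQ^{(l)}(U_{i-l},\chi).
\end{split}
\]
We take $\chi=U_{i+1}$. In the last sum we write
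\[
Q^{(l)}(U_{i-l},U_{i+1})=\frac d{dt}Q^{(l)}(U_{i-l},U_i)-Q^{(l+1)}(U_{i-l},U_i)-Q^{(l)}(U_{i-l+1},U_i).
\]
Integrating in time and using \eqref{forms}, we obtain
\[
e_i(t)^2\lesssim e_i(t)\sum_{l<i}e_l(t)+\int_0^t\Big(\sum_{l\le i}e_l^2+|g|_i^2\Big)\,dt' .
\]
Gronwall's inequality and induction on $i$ give $e_i\lesssim|g|_i$. Integration in time
also bounds $\Lambda^{-i/2}U_i|_1$ in $L^2$. Define
\[
N_{i,j}=\sum_{l\le i}\Lambda^{-l/2}\sup_t\|\nm U_l\|_j .
\]
By \eqref{QtoW} we have proved
\begin{equation}\label{Ni0}
N_{i,0}\lesssim|g|_i .
\end{equation}

To construct $U$, we use Galerkin's method in an increasing sequence of finite dimensional
subspaces with dense union in $\cE$. At the $n$-th stage we add $n^{-1}$ times the scalar
product of $\cE$ to $\mathfrak m$. This gives a nondegenerate linear system of ordinary
differential equations, whose solution is flat because $g$ is. The computation above applies
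to it, uniformly in $n$. A weak limit solves \eqref{weak}, is flat, and satisfies
\eqref{Ni0}, with $U_i\in L^\infty_t\cE$.

\medskip
\emph{b) Spatial derivatives.} Put $R=g-\partial_t(\nu\partial_tU)$. For almost every $t$,
\[
Q(U_i,\chi)=\int_\Omega(\partial_t^iR\,\chi)|_1-\sum_{l=1}^i\binom ilQ^{(l)}(U_{i-l},\chi).
\]
We apply Proposition~\ref{p:neu} to $U_i$, by induction on $j$ and, for fixed $j$, on $i$.
The first term on the right is covered by Lemma~\ref{l:bdry}, together with
\[
\Lambda^{-i/2}\|\nm\partial_t^iR\|_j\lesssim\Lambda\big(N_{i+2,j}+|g|_{k'}\big).
\]
Consider a term in the sum. By \eqref{QA} it contributes
$\bff=(\partial_t^l\bA)\nm U_{i-l}$. For $\chi=\chi(y)$ we have
$Q(U,\chi)=\int J\,\overline{ZU}\cdot D\chi$. So it contributes to $f$ the divergence of a
$\sigma$ average which is linear in $\nm U_{i-l}$. For these contributions,
\[
\Lambda^{-1}\|f\|_j+\|\bff\|_{j+1}\lesssim\Lambda^{l/2}\|\nm U_{i-l}\|_{j+1},
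\]
and the right side is controlled by the induction on $i$. Altogether,
\[
N_{i,j+1}\lesssim N_{i+2,j}+\Lambda N_{i+2,0}+\Lambda|g|_{k'} .
\]
With \eqref{Ni0}, this gives $N_{i,j}\lesssim\Lambda|g|_{k'}$ for all $i,j$ in the required
range.

Let $\varphi=U|_1$. Sobolev's embedding costs a factor $\Lambda^d$ and gives the stated
bound. Continuity in time follows from the bound on one more time derivative. Testing
\eqref{weak} with $\chi\in\cW_D$ shows that $U$ is the harmonic extension of $\varphi$.
Testing it with $\chi\in C_c^\infty(\Omega)$ then gives \eqref{wave}.

\medskip
\emph{c) Uniqueness.} The harmonic extension of a solution in $C^{r_0+2}$ belongs to
$C^2([0,T];\cE)$. It satisfies \eqref{weak} by Lemma~\ref{l:dense}. If $g=0$, the estimate
for $e_0$ shows that it vanishes.
\end{proof}

\subsection{The approximate inverse}

\begin{proposition}\label{p:inverse}
For each $k\ge r_1$ there is $k'\ge k$ with the following property. If $|u|_{k',r_1}\le M$,
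$\mu$ is small, and $f\in C^{k'}$ is flat, then there is a flat $\dot u\in C^k$ with
\begin{equation}\label{inverse}
|\dot u|_k\lesssim\Lambda^{r_1}|f|_{k'},\qquad
\|F'(u)\dot u-f\|_{L^\infty}\lesssim\|F(u)\|_{C^1}\|\dot u\|_{L^\infty}.
\end{equation}
If $F(u)=0$, then $\dot u$ is the only flat solution in $C^{r_1}$ of $F'(u)\dot u=f$.
\end{proposition}

\begin{proof}
Define $f_1,f_2$ by \eqref{f12}. Let $\varphi$ solve \eqref{wave} with
$g=\partial_t(\nu f_2)-Jf_1$, so that $|\varphi|_{k+r_0}\lesssim\Lambda^{d+2}|f|_{k'}$. Then
$\zeta^*=(f_2-\partial_t\varphi)/\mathfrak a$ satisfies
\[
\partial_t(J\zeta^*)=J(G\varphi+f_1),\qquad\partial_t\varphi+\mathfrak a\zeta^*=f_2 .
\]
For each $y$, solve the linear ordinary differential equation
\[
\partial_t(\dot X,\dot q)=\mathcal M\,(\dot X,\dot q)
+\big(V[\varphi],\theta[\varphi]/h_0\big)+(f_X,f_q)
\]
with zero data, and define $\dot\Psi$ by \eqref{good}. By Proposition~\ref{p:dir} b) and
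\eqref{rules}, the source is $O(\Lambda^{2r_0+d+2}|f|_{k'})$ in $|\cdot|_k$. Since
$|\mathcal M|_k\lesssim1$, Gronwall's inequality bounds the $y$ derivatives of the solution.
The equation itself bounds the time derivatives. This proves the first estimate.

By \eqref{Mdef} we have $F'(u)\dot u=(f_X,f_q,f_\Psi')$ for some $f'_\Psi$. Let $\zeta$ be
given by \eqref{good}. Lemma~\ref{l:reduce} yields
\[
\partial_t\big(J(\zeta-\zeta^*)\big)\equiv0,\qquad
f_\Psi'-f_\Psi\equiv\mathfrak a(\zeta-\zeta^*).
\]
Since $\zeta=\zeta^*=0$ at $t=0$, the second estimate follows.

Finally, suppose that $F(u)=0$ and $F'(u)\dot u=0$. Then \eqref{reduced} holds exactly, so
$\varphi$ solves \eqref{wave} with $g=0$ and therefore vanishes. The ordinary differential
equation gives $(\dot X,\dot q)=0$, and then $\dot\Psi=0$.
\end{proof}

\section{Difference bounds and uniqueness}\label{s:diff}

For $s\ge r_1$, let $s'$ be the index $k'$ of Proposition~\ref{p:inverse} for $k=s$, and put
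$l(s)=s'+r_0$.

\begin{proposition}\label{p:diff}
Let $u$ be an $M$-nondegenerate solution of \eqref{main} with $\|u\|_{C^{l(s)}}\le M$, and let
$\mu$ be small. If $\dot u$ is flat and small in $C^{l(s)}$, then
\[
\|\dot u\|_{C^s}\lesssim\|F_\mu(u+\dot u)\|_{C^{s'}}+\|\dot u\|_{C^{l(s)}}^2 .
\]
\end{proposition}

\begin{proof}
The function $f=F_\mu'(u)\dot u$ is flat. By Proposition~\ref{p:dir} c), it differs from
$F_\mu(u+\dot u)$ by $O(\|\dot u\|^2_{C^{l(s)}})$ in $C^{s'}$. Now apply
Proposition~\ref{p:inverse}, including its uniqueness statement, with $\Lambda=1$.
\end{proof}

We can now fix $s_0=4\,l(r_1)$.

\begin{proposition}\label{p:unique}
Let $u$ be an $M$-nondegenerate solution of \eqref{main} with $\|u\|_{C^{s_0}}\le M$, and let
$\mu$ be small. Every nondegenerate solution $u'\in C^{s_0}$ with the same data equals $u$.
\end{proposition}

\begin{proof}
It suffices to show that if the solutions agree at one time, say $t=0$, then they agree on a
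short interval $[0,\tau]$. On such an interval $u'(t)$ is close to $u(t)$, so
Proposition~\ref{p:dir} applies to both. The equation determines the time derivatives at
$t=0$ successively. Hence $\dot u=u'-u$ is flat in $C^{s_0}$, and its $C^{s_0}$ norm on
$[0,\tau]$ tends to zero with $\tau$. Proposition~\ref{p:diff} and \eqref{interp} give, on
$[0,\tau]$,
\[
\|\dot u\|_{C^0}\lesssim\|\dot u\|_{C^{l(r_1)}}^2\lesssim\|\dot u\|_{C^0}\|\dot u\|_{C^{s_0}},
\]
with constants independent of $\tau$. So $\dot u=0$ for small $\tau$.
\end{proof}

\section{Construction of regular solutions}\label{s:exist}

Here we prove Theorem~\ref{t:stab}. We may assume $\delta>0$. Given $s\ge s_0$, choose
\[
r=l(s),\qquad p=30r,\qquad k=r+4p .
\]
Let $k'$ be given by Proposition~\ref{p:inverse}, and put
\[
K=20k',\qquad m=K+(K+2)r_0 .
\]
Only finitely many indices occur below, so a single $\mu_0$ serves for all of them.

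\subsection{Matching the initial data}
Define the formal time derivatives of the solution at $t=0$ by
\begin{equation}\label{jets}
c_0=u_{in},\qquad
c_{i+1}=\partial_t^i\,\cN_\mu\Big(\sum_{l\le i}\frac{t^l}{l!}c_l\Big)\Big|_{t=0}.
\end{equation}
The derivatives $\partial_t^i\underline u(0)$ satisfy the same recursion, up to errors
$O(\delta)$. By Proposition~\ref{p:dir} c) and induction,
\[
\|c_i-\partial_t^i\underline u(0)\|_{C^{m-ir_0}}\lesssim\delta,\qquad i\le K+1 .
\]
Our first approximation is
\[
u_0=\underline u+\sum_{i\le K+1}\frac{t^i}{i!}\big(c_i-\partial_t^i\underline u(0)\big).
\]
It has the data $u_{in}$, its residual $F_\mu(u_0)$ is flat in $C^K$, and
\begin{equation}\label{start}
\|u_0-\underline u\|_{C^{K+r_0}}+\|F_\mu(u_0)\|_{C^K}\le C_0\delta .
\end{equation}

\subsection{The iteration}
Let $\Lambda_0=(C_0\delta)^{-1/p}$ and $\Lambda_{n+1}=\Lambda_n^{3/2}$. We construct $u_n$ so
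that $u_n-u_0$ is smooth and flat, and so that, with parameter $\Lambda=\Lambda_n$,
\begin{equation}\label{induct}
u_n\text{ is $2M$-nondegenerate},\qquad |u_n|_{K+r_0,r}\le2M,\qquad
\|F_\mu(u_n)\|_{L^\infty}\le\Lambda^{-p}.
\end{equation}
For $n=0$ this follows from \eqref{start}, if $\delta_0$ is small.

Assume \eqref{induct} up to stage $n$, and write $\Lambda=\Lambda_n$. The residual
$F_\mu(u_n)$ is flat, and $|F_\mu(u_n)|_K\lesssim1$ by Proposition~\ref{p:dir} b). By
\eqref{interp},
\[
|F_\mu(u_n)|_{k'}\lesssim\Lambda^{-0.9p}.
\]
Let $\dot u_n$ be given by Proposition~\ref{p:inverse} with $u=u_n$ and $f=-F_\mu(u_n)$. Since
$r\ge r_1$, we have
\begin{equation}\label{incr}
|\dot u_n|_k\lesssim\Lambda^{r-0.9p},\qquad
\|\dot u_n\|_{C^r}\lesssim\Lambda^{3r-0.9p}=\Lambda^{-0.8p}.
\end{equation}
We set
\[
u_{n+1}=u_n+P_{\Lambda_{n+1}}\dot u_n .
\]
The norms decrease as the parameter grows. So \eqref{smooth} and \eqref{incr} give, with
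parameter $\Lambda_{n+1}$,
\[
|u_{n+1}-u_0|_{K+r_0,r}\lesssim\sum_{i\le n}\Lambda_i^{-0.8p}\lesssim\delta^{0.8}.
\]
For small $\delta_0$, this proves the first two conditions in \eqref{induct} at stage $n+1$.

For the third, Proposition~\ref{p:dir} c) gives, in $L^\infty$,
\[
F_\mu(u_{n+1})=\big(F_\mu(u_n)+F_\mu'(u_n)\dot u_n\big)
+O\big(\|\dot u_n-P_{\Lambda_{n+1}}\dot u_n\|_{C^r}\big)+O\big(\|\dot u_n\|_{C^r}^2\big).
\]
By \eqref{inverse}, \eqref{smooth} and \eqref{incr}, the three terms are bounded by constant
multiples of
\[
\Lambda^{2+r-1.8p},\qquad \Lambda^{3r-0.9p-(k-r)/4}=\Lambda^{-1.8p},\qquad\Lambda^{-1.6p},
\]
respectively. Their sum is $O(\Lambda^{-1.6p})$. For small $\delta_0$ this is at most
$\Lambda^{-1.5p}=\Lambda_{n+1}^{-p}$, which closes the induction.

\subsection{The limiting solution}
By \eqref{smooth} and \eqref{incr}, the sequence $u_n$ converges in $C^r$. The limit $u$ is
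$2M$-nondegenerate and solves \eqref{main}. The difference $u_0-u$ is flat, so $u(0)=u_{in}$,
and $\|u_0-u\|_{C^r}\lesssim\delta^{0.8}$. Since $r=l(s)$, Proposition~\ref{p:diff} and
\eqref{start} improve this to
\[
\|u_0-u\|_{C^s}\lesssim\delta+\delta^{1.6}\lesssim\delta .
\]
Together with \eqref{start}, this gives $\|u-\underline u\|_{C^s}\lesssim\delta$. Uniqueness
follows from Proposition~\ref{p:unique}. This proves Theorem~\ref{t:stab}. \qed

\section{The shallow water limit}\label{s:limit}

\subsection{Proof of Theorem~\ref{t:limit}}
Let $X$ be the flow of $v$, and set
\[
q=\frac1J,\qquad
\Psi=\psi_0+\int_0^t\Big(\frac12|v|^2-\eta\Big)\circ X\,dt' .
\]
Conservation of mass gives $h\circ X=h_0q$. In particular $h\circ X$ is smooth, as are
$v\circ X=\partial_tX$ and $\Psi$. The momentum equation gives
\[
\partial_t\big(\nabla\Psi-(\partial_yX)^T\,v\circ X\big)=0,
\]
so $v\circ X=D\Psi$. Thus $u^0=(X,q,\Psi)$ is smooth and solves $\partial_tu^0=\cN_0(u^0)$. By
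compactness it is $M$-nondegenerate for some $M$. Proposition~\ref{p:dir} c) gives
\[
\|F_\mu(u^0)\|_{C^m}=\|(\cN_0-\cN_\mu)(u^0)\|_{C^m}\lesssim\mu .
\]
Theorem~\ref{t:stab}, with $\underline u=u^0$ and $u_{in}=u^0(0)$, now gives existence on
$[0,T]$ and the bound \eqref{rate}. The statement about the shorelines is the restriction of
\eqref{rate} to $\partial\Omega$. The statement about the velocity follows from \eqref{vel} and
Proposition~\ref{p:dir} a). \qed

\subsection{Proof of Theorem~\ref{t:lwp}}
Let $m$ correspond to $s$ in Theorem~\ref{t:stab}, and let $m_1$ correspond to $2m+1$. Define
$c_i$ by \eqref{jets}, with $u_{in}=(\mathrm{id},1,\psi_0)$, and put
\[
\underline u=\sum_{i\le m_1+1}\frac{t^i}{i!}c_i .
\]
For small $\mu$, Proposition~\ref{p:dir} c) bounds $\underline u$ in $C^{2m_1}$ uniformly in
$\mu$. It is therefore uniformly nondegenerate on some interval $[0,T_0]$. Its residual is
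bounded in $C^{m_1+1}$, and the time derivatives of the residual of order at most $m_1$ vanish
at $t=0$. Hence on $[0,T]$ we have $\|F_\mu(\underline u)\|_{C^{m_1}}\lesssim T$.

For small $T$, independent of $\mu$, Theorem~\ref{t:stab} gives solutions $u^\mu$ which are
uniformly nondegenerate and uniformly bounded in $C^{2m+1}$. By the Arzel\`a--Ascoli theorem,
they converge in $C^{2m}$ along a sequence $\mu\to0$. By Proposition~\ref{p:dir} c), the limit
$u^0$ solves $\partial_tu^0=\cN_0(u^0)$, and $\|F_\mu(u^0)\|_{C^m}\lesssim\mu$. We apply
Theorem~\ref{t:stab} once more, with $\underline u=u^0$. By uniqueness the resulting solution is
$u^\mu$, so \eqref{rate} holds for all small $\mu$. \qed

\end{document}
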